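# The price of robustness to dependence: an efficiency bound for all tests, and what clustering loses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much power, or interval length, must be given up to make inference on a regression coefficient valid over a class of error covariances. The loss is governed by one Frobenius projection onto the class. The lower bound holds for all procedures. Under a regularity condition, an explicit HAC interval attains it with the exact constant and is valid for heterogeneous, non-Gaussian errors. For correlation bounds on a metric space or network, the loss and the optimal kernel have closed forms. We also find the order of the loss from clustering with any balanced partition. On a $d$-dimensional grid with rapidly decaying correlations, the best number of clusters is of order $n^{1/(d+1)}$, and even then clustering is polynomially suboptimal. For time series, we extend the Lazarus–Lewis–Stock size–power frontier from kernel and series tests to all tests.

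## 1. Introduction

Suppose that all we know about the error covariance is that it lies in a given class. For example, correlations may be known to decay with distance. We may cluster, use a HAC estimator or do anything else, and we may tune the method on the data. How short can a valid confidence interval be? Which interval is shortest? Is clustering competitive?

**Best previous results.**

- *Clusters.* Cao, Hansen, Kozbur and Villacorta (2021) prove asymptotic validity of the tests of Ibragimov and Müller (2010) and Canay, Romano and Shaikh (2017) with a bounded number of $k$-medoids clusters. They choose $k$ by simulated weighted power, without an optimality theorem. Leung (2023) shows that network clusters are asymptotically independent exactly when their conductance vanishes. Leung (2025) studies $k$-medoids with growing $k$ for experimental design.
- *Spatial and network HAC.* Conley (1999), Kelejian and Prucha (2007), and Kojevnikov, Marmer and Song (2021) prove consistency.
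- *Optimality within a family.* Building on Velasco and Robinson (2001) and Sun, Phillips and Jin (2008), Lazarus, Lewis and Stock (2021) derive a size–power frontier. It covers kernel and orthonormal-series tests for stationary Gaussian time series.
- *Bounds for general procedures.* Dou (2024) derives optimal tests in a Gaussian time-series location model, using a Whittle-type approximation. Müller and Watson (2022) compute numerical lower bounds on expected length for particular spatial designs and correlation classes.

To my knowledge, no analytic efficiency bound was known for general covariance classes, and even the optimal rate was unknown for spatial and network data.

**What is new.**

1. A finite-sample lower bound for all tests, and a necessary and sufficient condition for efficient robust inference over any convex cone of covariances (Theorems 1 and 2).
2. A feasible interval that attains the bound with the exact constant, and whose validity requires neither normality nor stationarity (Theorem 3).
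3. The optimal loss and kernel for correlation bounds on an arbitrary index set (Theorem 4).
4. Matching upper and lower bounds for clustering, and the optimal number of clusters (Theorem 5).
5. The Lazarus–Lewis–Stock frontier for all tests (Theorem 6).

**Scope.** Regressors are fixed. As in Müller and Watson (2022), validity is required over the whole class, and the exact constant concerns performance under i.i.d. Gaussian errors. Theorem 4 also gives the optimal rate uniformly over the class.

**Borrowed ideas.** The lower bound uses a least favorable distribution, as in Elliott, Müller and Watson (2015). The duality is a second-order analogue of the theory of linear functionals in Donoho (1994) and Armstrong and Kolesár (2018). Conservative quadratic forms appear in Aronow and Samii (2017) and Harshaw, Middleton and Sävje (2021). Adding small noise to avoid Cramér's condition follows Lahiri (1993).

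## 2. Setting and results

We observe
$$y=\theta e+X\beta+u\in\mathbb R^n,\qquad Eu=0,\qquad \operatorname{Cov}u=\Sigma .$$
Here $e$ is a unit vector orthogonal to the columns of $X$. Any regression coefficient takes this form after partialling out and rescaling. The *mean model* has $e=n^{-1/2}\mathbf 1$ and no $X$.

Let $H$ be the projection onto the span of $(e,X)$, whose dimension is fixed, and let $M=I-H$. Put $\hat\theta=e'y$, $\hat u=My$ and $\sigma^2=e'\Sigma e$.

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Frobenius product and norm, $|\cdot|_\infty$ for the largest absolute entry, and $\circ$ for the entrywise product. For a symmetric matrix or array, $\|\cdot\|_r$ is the largest absolute sum with one index fixed. Fix $K\ge3$ and $\alpha\in(0,1)$, and let $z=\Phi^{-1}(1-\alpha/2)$. Positive constants $c,C$ depend only on fixed parameters, never on $n$ or on the law of $u$.

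### 2.1 The criterion

A test of $\theta=0$ is described by its acceptance probability $\psi(y)\in[0,1]$. It is *valid* over a class of error laws if its null rejection probability is at most $\alpha$ for each law in the class. Its risk is
$$R(\psi)=\int E\psi(\theta e+Z)\,\nu(d\theta),\qquad Z\sim N(0,I).$$
We allow two kinds of weight $\nu$:

- If $\nu\neq\delta_0$ is a symmetric probability measure, $R$ is weighted average type II error, the criterion of Cao et al.
- If $\nu$ is Lebesgue measure, $R$ is the expected length of the associated translation-equivariant confidence set (Pratt 1961).

Our lower bounds also apply to the worst-case expected length of a non-equivariant confidence set $\mathcal I$. To see this, average $1\{t\in \mathcal I(y+te)\}$ over $|t|\le T$ and take a weak-* limit as $T\to\infty$. The limit is valid under the nondegenerate Gaussian laws in the class. By Fubini's theorem its risk is at most $\sup_\theta E|\mathcal I(\theta e+Z)|$.

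Let $f=\nu*\varphi$ and $F(x)=\int_{-x}^xf$. The two-sided test with known variance has risk $F(z)$. Define
$$h(s)=\frac{f(s)}{\varphi(s)}=\int\cosh(s\theta)e^{-\theta^2/2}\nu(d\theta),\qquad \kappa=\frac{zh'(z)}{h(z)},\qquad \mathcal E(\psi)=\frac{R(\psi)-F(z)}{zf(z)} .$$
Let $\mathcal E^*(\mathcal P)$ be the infimum of $\mathcal E$ over all tests valid over $\mathcal P$. For expected length, $\kappa=z^2$ and the length equals $2z(1+\mathcal E/2)$.

### 2.2 The efficiency bound

For symmetric matrices $\Delta$ and $W$, put
$$D(\Delta)=e'\Delta e-\frac{\|\Delta\|^2}{2\kappa},\qquad J(W)=\operatorname{tr}W-1+\frac\kappa2\|W\|^2 .$$

**Theorem 1.** Fix $w>0$ and let $\|\Delta\|\le c$. Let $\psi$ be any test, with rejection probabilities $\alpha_0$ under $N(0,I)$ and $\alpha_1$ under $N(0,I+\Delta)$. Then
$$\mathcal E(\psi)+\frac{(1-w)\alpha_0+w\alpha_1-\alpha}{z\varphi(z)}\ \ge\ D(w\Delta)-C\big(|\Delta e|^2+\|\Delta\|^3\big).$$

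We use $w=1$ except in Theorem 6. The bound covers every data-driven choice of clusters, bandwidth or critical value.

Call $W$ *conservative* for a set $\mathcal S$ of covariance matrices if $\langle W,\Sigma\rangle\ge e'\Sigma e$ for all $\Sigma\in\mathcal S$. Let $\mathcal G(\mathcal S)$ consist of the laws $N(0,\Sigma)$ with $\Sigma\in\mathcal S$ of condition number at most $K$.

**Theorem 2.** Let $\mathcal S\ni I$ be a closed convex cone of covariance matrices. Let $\Sigma^*$ be the Frobenius projection of $I+\kappa ee'$ onto $\mathcal S$, and define
$$W^*=\frac{\Sigma^*-I}{\kappa},\qquad \Pi=\frac\kappa2-\frac{\operatorname{dist}^2(I+\kappa ee',\mathcal S)}{2\kappa}.$$

(a) $\displaystyle \Pi=\max_{\Sigma\in\mathcal S}D(\Sigma-I)=\min_{W\text{ conservative}}J(W)$. The optima are attained at $\Sigma^*$ and $W^*$.

(b) $\mathcal E^*(\mathcal G(\mathcal S))\ge c\,\Pi$. If $\Pi\le c$, then $\mathcal E^*(\mathcal G(\mathcal S))\le C\sqrt\Pi$.

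Thus valid tests that are asymptotically as good as the known-variance test exist if and only if $\Pi\to0$.

### 2.3 Attaining the bound

Let $\varepsilon=\varepsilon_n$ and assume
$$\max_iH_{ii}\le K/n,\qquad n\varepsilon\to\infty,\qquad \varepsilon\le n^{-1/K}. \tag{A}$$
Put $\ell=\log(n\varepsilon)$. Let $B$ be a known symmetric 0–1 matrix with unit diagonal and at most $\ell$ ones per row; it marks near neighbors. Fix $\omega_n\to0$ with $\omega_n\ge\sqrt\varepsilon$.

Let $\mathcal P(\mathcal S)$ consist of all mean-zero laws with $\Sigma\in\mathcal S$ that satisfy, after rescaling to $\sigma=1$,
$$\max_i\sum_{i_2,\dots,i_k}|\operatorname{cum}(u_i,u_{i_2},\dots,u_{i_k})|\le k!K^k\quad(k\ge2),\qquad \|\Sigma-B\circ\Sigma\|_r\le\omega_n. \tag{B}$$
The cumulant condition holds, for example, for $u=\Gamma v$ when the $v_i$ are independent and uniformly subexponential and $\Gamma$ has bounded absolute row and column sums. This includes standard spatial autoregressions. Discrete errors are allowed.

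Call $W$ *regular* if
$$|W|_\infty=O(1/n),\qquad \|W\|_r=O(\varepsilon),\qquad \operatorname{tr}W=1+O(\varepsilon).$$
Given $W$, put $A=MWM$, $Q=\hat u'W\hat u$ and $\hat\Sigma=B\circ\hat u\hat u'$. Define
$$F_1(\Sigma)=\langle W-A,\Sigma\rangle,\qquad F_2(\Sigma)=\operatorname{tr}(A\Sigma A\Sigma),\qquad F_3(\Sigma)=e'\Sigma A\Sigma e .$$
Let $\hat a$ be the truncation to $[-1,1]$ of
$$\frac{F_1(\hat\Sigma)}{2Q}+\frac{(z^2+1)F_2(\hat\Sigma)-2(z^2-1)F_3(\hat\Sigma)}{4Q^2}.$$
Let $\eta^2=\varepsilon/\ell$, and draw an independent $\xi$ with density proportional to $(\sin x/x)^6$. The proposed interval is
$$\hat\theta+\sqrt{Q_+}\,\big[\eta\xi\pm z(1+\hat a+\zeta)\big]. \tag{1}$$

**Theorem 3.** Assume (A).

(a) Let $W$ be regular and conservative for $\mathcal S\ni I$. With $\zeta=0$, interval (1) has coverage at least $1-\alpha-o(\varepsilon)$ uniformly over $\mathcal P(\mathcal S)$. For some deterministic $\zeta=o(\varepsilon)$, it is valid over $\mathcal P(\mathcal S)$ for all large $n$. In both cases
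$$\mathcal E=J(W)+o(\varepsilon).$$
Its expected length is $2z\langle W,\Sigma\rangle^{1/2}(1+O(\varepsilon))$ uniformly over the class.

(b) In the setting of Theorem 2, suppose $\varepsilon=\Pi$ and $W^*$ is regular. Then
$$\boxed{\ \mathcal E^*(\mathcal P(\mathcal S))=(1+o(1))\,\Pi\ }$$
and (1) with $W=W^*$ attains this value.

### 2.4 Metric spaces and networks

Let $\rho$ be a symmetric nonnegative matrix with unit diagonal. Let $\mathcal S_\rho$ be the set of covariance matrices with
$$|\Sigma_{ij}|\le\rho_{ij}\sqrt{\Sigma_{ii}\Sigma_{jj}} .$$
This is a closed convex cone, because the geometric mean is concave.

For $i\ne j$ put $w_{ij}=\min(|e_ie_j|,\rho_{ij}/\kappa)$, and define
$$W^\rho_{ij}=\operatorname{sign}(e_ie_j)\,w_{ij},\qquad W^\rho_{ii}=e_i^2+\sum_{j\ne i}\rho_{ij}(|e_ie_j|-w_{ij}),$$
$$\Pi_\rho=\kappa\sum_{i\ne j}w_{ij}\Big(|e_ie_j|-\frac{w_{ij}}2\Big).$$
In the mean model, $W^\rho$ is a HAC estimator with a corrected diagonal and kernel
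$$\min(1,\ n\rho_{ij}/\kappa).$$
This is a flat-top kernel (compare Politis and Romano 1995) whose tail is the correlation bound itself.

**Theorem 4.**

(a) Consider the mean model with $\|\rho\|_r\le K$, and let
$$\varepsilon_\rho=\frac1n\sum_{i,j}\min\Big(\rho_{ij},\frac1n\Big).$$
For every $n$, $\mathcal E^*(\mathcal G(\mathcal S_\rho))\ge c\,\varepsilon_\rho$. If $\varepsilon_\rho\le c$, then also $\mathcal E^*(\mathcal G(\mathcal S_\rho))\le C\varepsilon_\rho$.

(b) In the regression model, suppose that (A) holds with $\varepsilon=\Pi_\rho$ and that $\max_i\sum_j\min(\rho_{ij},1/n)=O(\Pi_\rho)$. Then $\mathcal E^*(\mathcal P(\mathcal S_\rho))\sim\Pi_\rho$, and (1) with $W=W^\rho$ attains this value. Its expected length is $2z\sigma(1+O(\Pi_\rho))$ uniformly over the class.

**Examples (mean model).** Take the grid $\{1,\dots,m\}^d$ with $n=m^d$, and let $v_d$ be the volume of the unit ball. Riemann sums give the following values.

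| Correlation bound | $\Pi_\rho$ is asymptotic to |
|---|---|
| $b\cdot\mathrm{dist}^{-d-s}$, $s>0$ | $v_d\dfrac{(d+s)^2}{s(d+2s)}\,b^{d/(d+s)}(\kappa/n)^{s/(d+s)}$ |
| $e^{-\mathrm{dist}/b}$ | $\dfrac{\kappa v_d}{2}\,\dfrac{(b\log n)^d}{n}$ |

Summing over dyadic shells gives the same orders, row by row, on the Ahlfors $d$-regular spaces of Cao et al. So part (b) applies there. If $B$ marks balls of slowly growing radius, the second condition in (B) holds automatically for a suitable $\omega_n$.

Next take any graph of maximum degree $D_0\ge3$, with $\rho_{ij}=q^{\mathrm{dist}(i,j)}$ and $q(D_0-1)<1$. Summing over distances gives
$$\varepsilon_\rho\le Cn^{-1+\log(D_0-1)/\log(1/q)}. \tag{2}$$

### 2.5 What clustering loses

Consider the mean model, expected length, and validity over $\mathcal G(\mathcal S_\rho)$ with $\|\rho\|_r\le K$. Partitions may depend on the locations in any way. A partition $\mathcal C$ into $k\ge2$ clusters is *balanced* if all cluster sizes lie in $[n/(Kk),\,Kn/k]$. Put
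$$\operatorname{cut}(\mathcal C)=\frac1n\sum_{i,j\text{ in different clusters}}\rho_{ij}.$$
The IM interval is the $t$-interval of the cluster means (Ibragimov and Müller 2010). The CCE interval uses the full-sample mean and the clustered standard error (Bester, Conley and Hansen 2011). We allow either to use any nonrandom critical value.

**Theorem 5.**

(a) Every valid procedure that uses only $k$ cluster means has $\mathcal E\ge c/k$. This includes the Canay–Romano–Shaikh test.

(b) For a balanced partition, every valid IM or CCE interval has
$$\mathcal E\ge c\,\big(1/k+\operatorname{cut}(\mathcal C)\big).$$
If $1/k+\operatorname{cut}(\mathcal C)\le c$, some valid CCE interval attains this order.

(c) On the $d$-dimensional grid, let $\rho_{ij}=\rho(i-j)$, where $\rho$ is positive at the unit vectors and $\sum_x|x|\rho(x)<\infty$. The smallest $\mathcal E$ among the intervals in (b), over all balanced partitions, is of order $n^{-1/(d+1)}$. Attaining this order requires $k\asymp n^{1/(d+1)}$. With such $k$, the $k$-medoids partition attains it.

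In the plane with exponential decay, the best clustering therefore loses order $n^{-1/3}$, whereas the optimal loss is of order $(\log n)^2/n$.

On a bounded-degree expander with the bound used in (2), every balanced partition has $\operatorname{cut}(\mathcal C)\ge c$. Clustering then loses a constant factor, although by (2) the optimal loss vanishes polynomially.

### 2.6 Time series

In the mean model, let $\mathcal S_b$ consist of the covariance matrices of stationary sequences whose autocovariances $\gamma_j$ and spectrum $g(\lambda)=\sum_j\gamma_j\cos j\lambda$ satisfy
$$g(0)>0,\qquad |\gamma_j|\le \frac{Kg(0)}{1+j^2},\qquad \Big|\frac{g(\lambda)}{g(0)}-1\Big|\le b\lambda^2 .$$
Take $\varepsilon=n^{-2/3}$ and let $B$ be banded.

**Theorem 6.**

(a) $\mathcal E^*(\mathcal P(\mathcal S_b))\sim\frac35\,b^{1/3}\big(\frac{3\pi\kappa}{2n}\big)^{2/3}$. Interval (1) with a quadratic spectral kernel attains this value.

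(b) Fix $p,s>0$. Suppose that a sequence of arbitrary tests satisfies three conditions:

- its rejection probability under $N(0,I)$ is $\alpha$;
- its size over $\mathcal G(\mathcal S_b)$ is at most $\alpha+sn^{-2/3}$;
- for every $\theta$, its power under $N(\theta e,I)$ is within $pn^{-2/3}$ of that of the known-variance test.

Then
$$p\sqrt{\frac{s}{2b}}\ \ge\ \frac{3\pi\sqrt{z\varphi(z)}}{5\sqrt{10}}\ \max_{\theta>0}\frac{z^2\theta}2\big[\varphi(z-\theta)-\varphi(z+\theta)\big].$$

At $\alpha=0.05$ the right side is approximately $0.3368$. This is the constant that Lazarus, Lewis and Stock obtained for kernel and series tests, with $2b$ in the role of their curvature parameter.

## 3. Proof of Theorem 1

Use coordinates $s=e'y$ and $r\in e^\perp$. Let $\Delta_\perp$ be the compression of $\Delta$ to $e^\perp$, and let $g$ be the component of $\Delta e$ in $e^\perp$.

Under $N(0,I+\Delta)$ we have $r\sim N(0,I+\Delta_\perp)$. Given $r$, the variable $s$ is normal with mean $m$ and variance $1+a$, where
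$$m=g'(I+\Delta_\perp)^{-1}r,\qquad a=e'\Delta e-g'(I+\Delta_\perp)^{-1}g .$$
Let $p(s\mid r)$ be this conditional density. Let $L(r)$ be the likelihood ratio of $N(0,I+\Delta_\perp)$ to $N(0,I)$. In this proof, $E$ refers to $r\sim N(0,I)$.

Put $\lambda=h(z)$ and $\alpha_w=(1-w)\alpha_0+w\alpha_1$. Since $0\le\psi\le1$,
$$R(\psi)-\lambda(1-\alpha_w)\ge-E\int\Big(\lambda\big[(1-w)\varphi(s)+wL\,p(s\mid r)\big]-f(s)\Big)_+ds. \tag{3}$$
In $L^1(ds)$,
$$p(s\mid r)=\varphi(s)\big[1+ms+\tfrac a2(s^2-1)\big]+O(m^2+a^2).$$
So the integral in (3) is at most $G(x)+CL(m^2+a^2)$, where $x=w\,(L-1,\ Lm,\ La/2)$ and
$$G(x_0,x_1,x_2)=\int\varphi(s)\Big(\lambda\big[1+x_0+x_1s+x_2(s^2-1)\big]-h(s)\Big)_+ds .$$

**Expansion of $G$.** We have $h''\ge h''(0)>0$. For small $x$, the expression inside the positive part is therefore strictly concave, with two simple zeros near $\pm z$. Hence $G$ is smooth near $0$. It is also globally Lipschitz, so its second-order Taylor remainder at $0$ is at most $C|x|^3$ for all $x$.

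The function $G$ is even in $x_1$. Differentiation gives
$$G(0)=\lambda(1-\alpha)-F(z),\qquad \partial_2G(0)=-2zf(z),\qquad \partial_0^2G(0)=\frac{2\lambda^2\varphi(z)}{h'(z)}=\frac{2zf(z)}\kappa .$$

**Moments of $x$.** If $d_i$ are the eigenvalues of $\Delta_\perp$, then
$$EL^q=\prod_i(1+d_i)^{-(q-1)/2}\big(1-(q-1)d_i\big)^{-1/2}.$$
Thus $EL^8\le C$ and $E(L-1)^2\le\frac12\|\Delta\|^2+C\|\Delta\|^4$.

The Gaussian quadratic polynomial $\log L$ has $L^6$ norm $O(\|\Delta\|)$, and $|L-1|\le(1+L)|\log L|$. Also, $m$ is centered Gaussian with variance $O(|\Delta e|^2)$, and $a=e'\Delta e+O(|\Delta e|^2)$. Consequently
$$Ex_0=0,\qquad Ex_2=\frac{wa}2,\qquad |Ex_0x_2|+E|x|^3\le C\|\Delta\|^3,$$
$$E\big[x_1^2+x_2^2+L(m^2+a^2)\big]\le C|\Delta e|^2 .$$

The expected integral in (3) is therefore at most
$$\lambda(1-\alpha)-F(z)-zf(z)D(w\Delta)+C\big(|\Delta e|^2+\|\Delta\|^3\big).$$
Substitute this into (3), divide by $zf(z)$, and use $\lambda/f(z)=1/\varphi(z)$. ∎

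## 4. Gaussian estimates and proof of Theorem 2

**Lemma 1.** Let $u\sim N(0,\Sigma)$. Suppose the eigenvalues of $\Sigma$ and the length of the vector $a$ lie in a fixed compact subset of $(0,\infty)$. Let $A$ be symmetric with $N=\langle A,\Sigma\rangle>0$. Uniformly for $x$ in compact subsets of $(0,\infty)$,
$$P\Big(\frac{(a'u)^2}{a'\Sigma a}\le x^2\,\frac{u'Au}{N}\Big)=2\Phi(x)-1+O\Big(\frac{\|A\|^2}{N^2}+\frac{|a'\Sigma A\Sigma a|}{N}\Big).$$

*Proof.* Rescale so that $a'\Sigma a=N=1$. Write $u=S\Sigma a+r$, where $S=a'u$ is independent of $r$. Then $u'Au=q_0+2q_1S+q_2S^2$, with
$$q_0=r'Ar,\qquad q_1=a'\Sigma Ar,\qquad q_2=a'\Sigma A\Sigma a .$$
We have $Eq_0=1-q_2$, $Eq_1=0$ and $E[(q_0-1)^2+q_1^2+q_2^2]\le C\|A\|^2$.

Given $r$, the probability is a bounded function of $(q_0,q_1,q_2)$. It is smooth near $(1,0,0)$, where it equals $2\Phi(x)-1$. Expand to first order, with a globally quadratic remainder, and take expectations. ∎

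Now suppose $A=MAM$, and consider the interval $\hat\theta\pm z(1+a)\sqrt{(y'Ay)_+}$ for a scalar $a$. Under i.i.d. Gaussian errors, $Q=y'Ay$ is independent of $\hat\theta$. It has mean $\operatorname{tr}A$, variance $2\|A\|^2$, and third absolute central moment $O(\|A\|^3)$.

The risk is $EF(z(1+a)\sqrt{Q_+})$. Expand at $(a,Q)=(0,1)$, using $F'=2f$ and $zf'(z)/f(z)=\kappa-z^2$. When $a$, $\operatorname{tr}A-1$ and $\|A\|$ are small, this gives
$$\mathcal E=2a+\operatorname{tr}A-1+\tfrac12(\kappa-z^2-1)\|A\|^2+O\big(a^2+(\operatorname{tr}A-1)^2+\|A\|^3\big). \tag{4}$$

**Lemma 2.** Let $\mathcal S\ni I$ be a cone, $A=MAM$ and $\delta\le c$. Suppose that $\operatorname{tr}A\le1+\delta$ and $\|A\|^2\le\delta$. Suppose also that
$$\langle A,\Sigma\rangle\ge1-\delta,\qquad |e'\Sigma A\Sigma e|\le\delta$$
for every law in $\mathcal G(\mathcal S)$ with $\sigma=1$. Then for a suitable constant $C_1$, the interval with $a=C_1\delta$ is valid over $\mathcal G(\mathcal S)$ and has $\mathcal E\le C\delta$.

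*Proof.* By scale invariance, monotonicity in the critical value and Lemma 1, coverage is at least
$$2\Phi\big(z(1+C_1\delta)\sqrt{1-\delta}\big)-1-C\delta .$$
This is at least $1-\alpha$ when $C_1$ is large and $\delta$ is small. The risk bound follows from (4). ∎

**Proof of Theorem 2.** (a) The identity
$$D(\Delta)=\frac{\kappa^2-\|\Delta-\kappa ee'\|^2}{2\kappa}$$
shows that the maximum equals $\Pi$ and is attained at $\Sigma^*$. If $W$ is conservative and $I+\Delta\in\mathcal S$, then
$$D(\Delta)\le\operatorname{tr}W-1+\langle W,\Delta\rangle-\frac{\|\Delta\|^2}{2\kappa}\le J(W).$$
Projection onto a convex cone gives $\langle I+\kappa ee'-\Sigma^*,\Sigma\rangle\le0$ on $\mathcal S$, with equality at $\Sigma^*$. So $W^*$ is conservative, and both inequalities above are equalities at $W=W^*$, $\Delta=\kappa W^*$.

(b) Conservativeness at $I$ gives $\operatorname{tr}W^*\ge1$. Hence $\|W^*\|^2\le2\Pi/\kappa\le1$ and $\operatorname{tr}W^*\le1+\Pi$.

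For a small constant $t$, the law $N(0,I+t\kappa W^*)$ belongs to $\mathcal G(\mathcal S)$. Concavity gives $D(t\kappa W^*)\ge t\Pi$. Theorem 1 then yields $\mathcal E^*\ge t\Pi-Ct^2\Pi\ge c\Pi$.

For the upper bound take $A=MW^*M$. Then $\|A\|\le\|W^*\|$, and $A-W^*$ has bounded rank and norm $O(\sqrt\Pi)$. Lemma 2 applies with $\delta=C\sqrt\Pi$. ∎

## 5. Proof of Theorem 3

Normalize $\sigma=1$. All estimates are uniform over $\mathcal P(\mathcal S)$. A quantity is *negligible* if it is $O(n^{-q})$ for every $q$. We repeatedly use $1/n=o(\varepsilon)$.

Since $|H|_\infty\le K/n$, regularity gives
$$|A-W|_\infty\le C\varepsilon/n,\qquad |A|_\infty\le C/n,\qquad \|A\|_r+\|A\|^2\le C\varepsilon. \tag{5}$$
Hence $F_j:=F_j(\Sigma)=O(\varepsilon)$ for $j=1,2,3$.

Put $b=\langle W,\Sigma\rangle-1\in[0,C]$ and $N=EQ=1+b-F_1$. Define
$$S=e'u,\qquad U=Q/N-1,\qquad V=U/\sqrt\varepsilon,\qquad v=2F_2/N^2,\qquad \gamma=F_3/N .$$
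Let $T=S(1+U)^{-1/2}$ if $|U|\le\frac12$, and $T=S$ otherwise.

Steps 1–3 prove that, uniformly for $x$ and $\eta'/\eta$ in compact subsets of $(0,\infty)$,
$$P(|T+\eta'\xi|\le x)=2\Phi(x)-1+x\varphi(x)\Big[(x^2-1)\gamma-\frac{(x^2+1)v}4\Big]+o(\varepsilon). \tag{6}$$

Let $\Lambda(\tau)$ be the cumulant series of $u$. By (B) and the arithmetic–geometric mean inequality, its term of degree $k$ is bounded by $K^k\sum_i|\tau_i|^k$. Thus $Ee^{\tau'u}=e^{\Lambda(\tau)}$ for complex $\tau$ with $|\tau|_\infty<1/K$. Also $|\partial_i\Lambda|\le C$ when $|\tau|_\infty\le1/(2K)$.

### Step 1. Moments

We claim that
$$|\operatorname{cum}_m(Q)|\le(Cm)^{4m}\varepsilon^{m-1}\qquad(m\ge2). \tag{7}$$
The formula of Leonov and Shiryaev (1959) expresses the joint cumulant of $m$ products $u_{i_l}u_{j_l}$ as a sum over partitions of the $2m$ positions. Only partitions that connect all $m$ pairs appear, and each contributes the product of its block cumulants. Singleton blocks vanish here.

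Fix such a partition, with $k\le m$ blocks. View the blocks as vertices and the $m$ factors $A_{i_lj_l}$ as edges. This graph is connected, so choose a spanning tree. Bound each of the other $m-k+1$ edges by $C/n$.

Now sum over the indices, working from the leaves to the root. A block of size $q$ contributes at most $q!K^q$, each tree edge contributes $C\varepsilon$, and the root contributes an additional factor $n$. The total is at most
$$(2m)!\,K^{2m}\,n\,(C/n)^{m-k+1}(C\varepsilon)^{k-1}\le(2m)!\,C^m\varepsilon^{m-1}.$$
There are at most $(2m)^{2m}$ partitions, which proves (7).

It follows that $|\operatorname{cum}_j(V)|\le(Cj)^{4j}\varepsilon^{j/2-1}$. By (B), the same bound holds for $S$. For even $m\le\varepsilon^{-1/30}$, the moment–cumulant identity gives
$$EV^m\le m!\,m^{-m/2}\exp\Big(\sum_{j=2}^m\frac{|\operatorname{cum}_j(V)|\,m^{j/2}}{j!}\Big).$$
The term $j=2$ is $O(m)$. For $j\ge3$, the $j$th term is at most $(Cm^{9/2}\varepsilon^{1/6})^j$, and these terms sum to $o(1)$. Therefore
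$$\|S\|_{L^m}+\|V\|_{L^m}\le C\sqrt m\qquad(m\le\varepsilon^{-1/30},\ m\text{ even}). \tag{8}$$
Taking $m\approx c\log^2n$ shows that the event $\max(|S|,|V|)>\log n$ has negligible probability.

### Step 2. Low frequencies

Put $t_0=\varepsilon^{-1/10}$. For complex $t$ with $|t|\le t_0+1$, let $E_t[\,\cdot\,]=E[\,\cdot\,e^{itS}]/Ee^{itS}$. The cumulants of $u$ under $E_t$ are the derivatives of $\Lambda$ at $ite$:
$$\operatorname{cum}_t(u_{i_1},\dots,u_{i_k})=\sum_{j\ge0}\frac{(it)^j}{j!}\operatorname{cum}(u_{i_1},\dots,u_{i_k},\underbrace{S,\dots,S}_{j}).$$
For $k\le4$, the $j$th term has $\|\cdot\|_r$ norm at most $C(C|t|/\sqrt n)^j$. This has three consequences under $E_t$:

- The mean is $\mu=it\Sigma e+O(|t|^2/n)$, entrywise.
- The covariance is $\Sigma_t=\Sigma+it\Sigma_1+O(|t|^2/n)$ in $\|\cdot\|_r$, where $\Sigma_1$ is real and $\|\Sigma_1\|_r=O(n^{-1/2})$.
- The third and fourth cumulant arrays have bounded $\|\cdot\|_r$ norm.

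From $E_tQ=\operatorname{tr}(A\Sigma_t)+\mu'A\mu$ and (5),
$$E_tU=ik_1t-\gamma t^2+O\big(|t|^2/n+\varepsilon|t|^3/\sqrt n\big),$$
where $k_1=O(n^{-1/2})$ is real. The variance of $Q$ under $E_t$ is
$$2\operatorname{tr}(A\Sigma_tA\Sigma_t)+4\mu'A\Sigma_tA\mu+4\sum A_{ij}(A\mu)_k\operatorname{cum}_t(u_i,u_j,u_k)+\sum A_{ij}A_{kl}\operatorname{cum}_t(u_i,u_j,u_k,u_l).$$
By (5), these four terms are respectively
$$2F_2+O(\varepsilon|t|/\sqrt n),\qquad O(\varepsilon^2|t|^2),\qquad O(\varepsilon|t|/\sqrt n),\qquad O(1/n).$$

Let $\chi_j(t)=E[U^je^{itS}]$. We have $\Lambda(ite)=-t^2/2+ik_0t^3+O(|t|^4/n)$, with $k_0=O(n^{-1/2})$ real. Hence
$$\chi_0=e^{-t^2/2}(1+ik_0t^3+r_0),\qquad \chi_1=e^{-t^2/2}(ik_1t-\gamma t^2+r_1),\qquad \chi_2=e^{-t^2/2}(v+r_2),$$
where the $r_j$ are analytic and $|r_j|\le o(\varepsilon)(1+|t|)^C$. By Cauchy's estimate, their first two derivatives satisfy the same bound for real $|t|\le t_0$.

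For real $t$,
$$e^{itT}=e^{itS}\Big[1+itS\Big(-\frac U2+\frac{3U^2}8\Big)-\frac{t^2S^2U^2}8\Big]+O\big((1+|tS|)^3|U|^3\big).$$
The main term has expectation $\chi_0-\frac t2\chi_1'+\frac{3t}8\chi_2'+\frac{t^2}8\chi_2''$. The terms containing $k_0$ and $k_1$ are purely imaginary. So, for $|t|\le t_0$,
$$\operatorname{Re}Ee^{itT}=e^{-t^2/2}\Big[1+\gamma\Big(t^2-\frac{t^4}2\Big)+v\Big(\frac{t^4}8-\frac{t^2}2\Big)\Big]+r(t), \tag{9}$$
where $\int_{|t|\le t_0}|r(t)|\,dt\le o(\varepsilon)+Ct_0^4\varepsilon^{3/2}=o(\varepsilon)$.

### Step 3. High frequencies

We first show that
$$Ee^{itS+isV}\text{ is negligible for }\ t_0/2\le|t|\le c\sqrt n,\quad |s|\le\varepsilon^{-1/100}. \tag{10}$$
Let $m$ be the largest even integer not exceeding $\varepsilon^{-1/30}$. Expand $e^{isV}$ to degree $m-1$. By (8), the expected remainder is at most $(C|s|/\sqrt m)^m$, which is negligible.

The Taylor polynomial is a polynomial in $u$ of degree below $2m$, and its absolute coefficients sum to at most $n^{Cm}$. On the polydisc of radius $1/n$ about $ite$ we have $|e^\Lambda|\le Ce^{-t^2/4}$. By Cauchy's estimate, the expectation of $e^{itS}$ times any of these monomials is at most $C(2m)!\,n^{2m}e^{-t^2/4}$ in absolute value.

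The total is at most $n^{Cm}e^{-t^2/4}$. This is negligible because $t^2\ge\varepsilon^{-1/5}/4\gg m\log n$, which proves (10).

Now let $t_0\le|t|\le6/\eta'$. Then $|t|=o(\sqrt n)$ and $|t|\sqrt\varepsilon\le\log n$. Let $G(x,y)$ be the function
$$\exp\big\{itx\big[(1+\sqrt\varepsilon\,y)^{-1/2}-1\big]\big\}$$
multiplied by a smooth cutoff that equals one on $[-\log n,\log n]^2$ and vanishes outside twice that square. By Step 1, $Ee^{itT}-E[e^{itS}G(S,V)]$ is negligible.

Every fixed derivative of $G$ is bounded by a power of $\log n$. Its Fourier transform therefore has $L^1$ norm at most a power of $\log n$, and has negligible mass outside the disc of radius $\varepsilon^{-1/100}$. Fourier inversion of $G$ and (10) show that $Ee^{itT}$ is negligible.

The characteristic function $\chi_\xi$ of $\xi$ is real, is supported on $[-6,6]$, and equals $1+O(t^2)$. We have
$$P(|T+\eta'\xi|\le x)=\frac1\pi\int\frac{\sin xt}{t}\,\operatorname{Re}Ee^{itT}\,\chi_\xi(\eta't)\,dt .$$
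Insert (9), the high-frequency bound and $\eta^2=o(\varepsilon)$. Under this inversion, $t^2e^{-t^2/2}$ contributes $2x\varphi(x)$ and $t^4e^{-t^2/2}$ contributes $-2(x^3-3x)\varphi(x)$. This proves (6).

### Step 4. Estimating the correction

We show that $F_j(\hat\Sigma)=F_j+o(\varepsilon)$ with probability $1-o(\varepsilon)$.

Let $P_j(u)=F_j(B\circ uu')$. These are homogeneous polynomials of degrees 2, 4 and 4, with coefficient arrays
$$(W-A)_{ij}B_{ij},\qquad A_{ij}B_{jk}A_{kl}B_{li},\qquad e_iB_{ij}A_{jk}B_{kl}e_l .$$
By (5), fixing any one index and summing absolute coefficients over the others gives at most $C\ell^2\varepsilon/n$.

*Residuals.* The bound on $\Lambda$ shows that $a'u$ is uniformly subexponential over unit vectors $a$. Outside a negligible event, therefore, $|u|_\infty\le\log^2n$ and $|\hat u-u|_\infty\le Cn^{-1/2}\log^2n$. On that set,
$$|P_j(\hat u)-P_j(u)|\le C\ell^2\varepsilon\, n^{-1/2}\log^8n=o(\varepsilon).$$

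*Variance.* Let $R_{ij}$ be the largest absolute cumulant of order between 2 and 8 that has $u_i$ and $u_j$ as its first two arguments. By (B), $\|R\|_r\le C$.

The covariance of two monomials is a sum of boundedly many products of cumulants. In each product, some block meets both monomials. So the covariance is at most $C\sum R_{ij}$, where $i$ and $j$ run over the indices of the two monomials. Hence
$$\operatorname{Var}P_j(u)\le Cn(\ell^2\varepsilon/n)^2 .$$
By Chebyshev's inequality, a deviation larger than $\varepsilon/\ell$ has probability $O(\ell^6/n)=o(\varepsilon)$.

*Mean.* We have $EP_1(u)=F_1(B\circ\Sigma)$. The polynomials $P_2$ and $P_3$ are quadratic forms in the entries of $B\circ uu'$, with coefficients $O(n^{-2})$. The covariance bound above gives
$$EP_j(u)-F_j(B\circ\Sigma)=O(\ell^2/n)=o(\varepsilon).$$
Finally, (B) and (5) give $|F_j(B\circ\Sigma)-F_j|\le C\varepsilon\omega_n$.

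Since $Q=N+o(1)$ outside a negligible event, with probability $1-o(\varepsilon)$ we have
$$\hat a=a+o(\varepsilon),\qquad a:=\frac{F_1}{2N}+\frac{(z^2+1)v}8-\frac{(z^2-1)\gamma}{2N}. \tag{11}$$

### Step 5. Coverage and risk

Let $0\le\zeta\le\varepsilon$. When $|U|\le\frac12$, interval (1) covers $\theta$ exactly when
$$|T+\sqrt N\eta\xi|\le z\sqrt N(1+\hat a+\zeta).$$
By (11), outside an event of probability $o(\varepsilon)$, the right side lies between two deterministic numbers of the form
$$z\Big[\sqrt{1+b}+\frac{(z^2+1)v}8-\frac{(z^2-1)\gamma}2+\zeta\Big]+O(\varepsilon b)+o(\varepsilon).$$
Apply (6) to these two numbers. The terms in $v$ and $\gamma$ cancel up to $O(\varepsilon b)$, and coverage equals
$$2\Phi(z\sqrt{1+b})-1+2z\varphi(z)\zeta+O(\varepsilon b)+o(\varepsilon).$$
For $0\le b\le C$ we have $2\Phi(z\sqrt{1+b})-1\ge1-\alpha+cb$, which absorbs the term $O(\varepsilon b)$. A suitable $\zeta=o(\varepsilon)$ absorbs the remaining uniform error. This proves both coverage claims.

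By (11), the truncation of $\hat a$ and Step 1,
$$E\big[|\hat a-a|\sqrt{Q_+}\big]=o(\varepsilon),\qquad E\sqrt{Q_+}=\sqrt N\,(1+O(\varepsilon)).$$
These give the claim about expected length.

Under i.i.d. Gaussian errors, $\hat\theta$ is independent of $(Q,\hat a,\xi)$. Since $f$ and $f'$ are bounded and $f$ is even, removing $\eta\xi$ changes the risk by $O(\eta^2)$. Replacing $\hat a+\zeta$ by $a$ changes it by $o(\varepsilon)$.

At $\Sigma=I$ we have $F_3=0$, so
$$2a=\operatorname{tr}(W-A)+\tfrac12(z^2+1)\|A\|^2+O(\varepsilon^2).$$
By (5), $\|A\|^2=\|W\|^2+O(\varepsilon^{3/2})$. Formula (4) now gives $\mathcal E=J(W)+o(\varepsilon)$, which proves (a).

For (b), the upper bound follows from (a) and Theorem 2(a). For the lower bound take $\Delta=\kappa W^*$. Then $\|\Delta\|_r=O(\varepsilon)$ and $\|\Delta\|^2=O(\varepsilon)$. So $N(0,I+\Delta)\in\mathcal P(\mathcal S)$ for large $n$, and Theorem 1 gives $\mathcal E^*\ge\Pi-O(\Pi^{3/2})$. ∎

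## 6. Proofs of Theorems 4–6

### Proof of Theorem 4

Write $W=W^\rho$ and $d_i=W_{ii}-e_i^2$. Then
$$\langle W,\Sigma\rangle-e'\Sigma e=\sum_id_i\Sigma_{ii}-\sum_{i\ne j}(e_ie_j-W_{ij})\Sigma_{ij}.$$
On $\mathcal S_\rho$ we have $|\Sigma_{ij}|\le\rho_{ij}(\Sigma_{ii}+\Sigma_{jj})/2$. So the last sum is at most $\sum_id_i\Sigma_{ii}$ in absolute value, and
$$0\le\langle W,\Sigma\rangle-\sigma^2\le2(\operatorname{tr}W-1)\max_i\Sigma_{ii}. \tag{12}$$

Whenever $w_{ij}<|e_ie_j|$, we have $\rho_{ij}=\kappa w_{ij}$. Hence
$$d_i=\kappa\sum_{j\ne i}w_{ij}(|e_ie_j|-w_{ij})\le\kappa e_i^2 .$$
Let $\Delta$ be the off-diagonal part of $\kappa W$. It satisfies $|\Delta_{ij}|\le\rho_{ij}$ and $\|\Delta\|\le\kappa$. Direct substitution gives
$$D(\Delta)=\Pi_\rho,\qquad J(W)=\Pi_\rho+\frac\kappa2\sum_iW_{ii}^2=\Pi_\rho+O(1/n).$$

(b) The hypotheses make $W$ regular. Theorem 3(a) gives the upper bound. Theorem 1, applied to $N(0,I+\Delta)\in\mathcal P(\mathcal S_\rho)$, gives the matching lower bound. The uniform length bound follows from (12).

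(a) In the mean model, $\varepsilon_\rho\asymp\Pi_\rho+1/n$. The cone contains $(1+\kappa/n)I$, and it contains $I+t\Delta$ for a small constant $t$. Hence $\Pi\ge c\,\varepsilon_\rho$, and Theorem 2(b) gives the lower bound.

For the upper bound let $A=MWM$ and normalize $\sigma=1$. The vectors $e$ and $\Sigma e$ have entries $O(n^{-1/2})$. Therefore
$$|\langle W-A,\Sigma\rangle|+|e'\Sigma A\Sigma e|\le\frac Cn\sum_{i,j}|W_{ij}|\le C\varepsilon_\rho .$$
Since also $J(W)\le C\varepsilon_\rho$, Lemma 2 applies with $\delta=C\varepsilon_\rho$. ∎

### Proof of Theorem 5

(a) Under $\Sigma=\tau I$, the standardized cluster sums follow our model in dimension $k$, with covariance $\tau I_k$. Apply Theorem 1 in that model with $\Delta=(t/k)I_k$. It gives $\mathcal E\ge(t-Ct^2)/k$. Take $t$ small.

(b) Both intervals have the form $a'y\pm x\sqrt{y'Ay}$ with $a'e=1$. For CCE, $a=e$. For IM, $a_i=\sqrt n/(kn_i)$, where $n_i$ is the size of the cluster containing $i$.

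Let $a_G$ be the restriction of $a$ to cluster $G$. After absorbing degrees-of-freedom factors into $x$,
$$A=(I-ea')'A_0(I-ea'),\qquad A_0=\sum_Ga_Ga_G' .$$
Balance gives $a_i\asymp n^{-1/2}$. It also shows that $A$ and $A_0$ have operator norm $O(1/k)$ and that $\|A\|^2=O(1/k)$. The difference $A-A_0$ has rank at most two.

Let $\rho^{\rm cut}$ keep only the entries of $\rho$ between different clusters. Take $\Sigma=I+\rho^{\rm cut}/(2K)$, whose Gaussian law is in $\mathcal G(\mathcal S_\rho)$. Since $|a|\ge1$,
$$\langle A,\Sigma\rangle=|a|^2+O(1/k),\qquad a'\Sigma a\ge1+c\operatorname{cut}(\mathcal C).$$
For large $k$, Lemma 1 and monotonicity in $x$ show that validity forces
$$x|a|\ge z\big(1+c\operatorname{cut}(\mathcal C)\big)-C/k .$$
Under i.i.d. errors the expected length is $2x|a|(1+O(1/k))$. Hence $\mathcal E\ge c\operatorname{cut}(\mathcal C)-C/k$. For bounded $k$ this holds trivially after enlarging $C$. A convex combination with (a) proves the lower bound.

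For CCE, every covariance in the class with $\sigma=1$ satisfies $\langle A_0,\Sigma\rangle\ge1-C\operatorname{cut}(\mathcal C)$. Lemma 2 applies with $\delta=C(1/k+\operatorname{cut}(\mathcal C))$.

(c) A subset $G$ of the grid has at least $c\min(|G|,n-|G|)^{1-1/d}$ boundary edges (Bollobás and Leader 1991). So every balanced partition has $\operatorname{cut}(\mathcal C)\ge c(k/n)^{1/d}$, and (b) gives
$$\mathcal E\ge c\big[1/k+(k/n)^{1/d}\big].$$
This is at least $cn^{-1/(d+1)}$, and it has that order only if $k\asymp n^{1/(d+1)}$.

It remains to treat $k$-medoids; Leung (2025, Theorem 1) gives a related result on cluster shape. The algorithm stops when no swap of one medoid lowers the sum of squared distances. Let $R$ be the largest distance from a point to its medoid, attained at $x_0$. Let $r$ be the smallest distance between two medoids.

Replace one medoid of a closest pair by $x_0$. At least $cR^d$ points lie within $R/4$ of $x_0$, and each gains at least $R^2/2$. At most $CR^d$ points lose, each by at most $2Rr+r^2$. Since the swap does not help, $r\ge cR$.

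Each cluster thus contains a grid ball of radius $cR$ and lies in one of radius $R$. So the partition is balanced, with a constant depending only on $d$, and $R\asymp(n/k)^{1/d}$.

Suppose $i$ and $i+x$ lie in different clusters and $|x|\le R$. Their medoids are within $3R$ of each other, and $i$ is within $|x|$ of their bisecting hyperplane. Each medoid has boundedly many such neighbors. Each corresponding slab contains $O(|x|R^{d-1})$ points of the cluster.

The fraction of points $i$ separated from $i+x$ is therefore $O(|x|/R)$, a bound that is trivial for $|x|>R$. Summing against $\rho(x)$ gives $\operatorname{cut}(\mathcal C)\le C(k/n)^{1/d}$. Now apply (b). ∎

### Proof of Theorem 6

For $\tau\asymp n^{-1/3}$, let
$$q(\lambda)=\frac3{4\tau}\Big(1-\frac{\lambda^2}{\tau^2}\Big)_+,\qquad q_j=\int q(\lambda)\cos j\lambda\,d\lambda .$$
The $q_j$ are the quadratic spectral weights, and $|q_j|\le\min(1,C/(\tau j)^2)$. Let $W_\tau=(q_{i-j}/n)_{i,j}$. Then $\operatorname{tr}W_\tau=1$ and $\|W_\tau\|_r=O(n^{-2/3})$. Parseval's identity and Fourier inversion give
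$$\|W_\tau\|^2\sim\frac{6\pi}{5n\tau},\qquad e'W_\tau e\sim\frac{3\pi}{2n\tau}.$$

*Upper bound.* Normalize $g(0)=1$. On $\mathcal S_b$ we have $\sigma^2=1+O(n^{-1}\log n)$ and
$$\langle W_\tau,\Sigma\rangle=\int qg+O(n^{-1}\log n)\ge1-\frac{b\tau^2}5-O(n^{-1}\log n).$$
So $W=(1+b\tau^2/5+Cn^{-1}\log n)W_\tau$ is conservative and regular, with
$$J(W)\sim\frac{b\tau^2}5+\frac{3\pi\kappa}{5n\tau}.$$
Choose $\tau^3=3\pi\kappa/(2bn)$. Then $J(W)\sim\Gamma n^{-2/3}$, where $\Gamma=\frac35b^{1/3}(3\pi\kappa/2)^{2/3}$. Theorem 3(a) gives the upper bound.

*Lower bound.* Fix $w>0$. Take $\tau^3=3\pi\kappa/(2wbn)$ and $\Delta=\kappa W_\tau/w$. The matrix $I+\Delta$ is the covariance of the stationary sequence with spectrum $1+b(\tau^2-\lambda^2)_+$. For large $n$, its Gaussian law lies in both $\mathcal G(\mathcal S_b)$ and $\mathcal P(\mathcal S_b)$. Moreover
$$D(w\Delta)\sim w^{1/3}\Gamma n^{-2/3},\qquad |\Delta e|^2+\|\Delta\|^3=O(1/n).$$
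Theorem 1 with $w=1$ completes (a).

For (b), take $\nu=\frac12(\delta_\theta+\delta_{-\theta})$. Put $p'=p/(zf(z))$ and $s'=s/(z\varphi(z))$. Since $\alpha_0=\alpha$, Theorem 1 gives
$$p'+ws'\ge w^{1/3}\Gamma\qquad\text{for every }w>0 .$$
Choosing $w=p'/(2s')$ yields
$$p'^2s'\ge\frac{4\Gamma^3}{27}=\frac{9\pi^2\kappa^2b}{125}.$$
Substitute $z\kappa f(z)=\frac12z^2\theta\,[\varphi(z-\theta)-\varphi(z+\theta)]$ and maximize over $\theta$. ∎
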